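\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}

\newcommand{\mc}{\mathcal}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\eps}{\epsilon}
\newcommand{\cjg}{\langle}
\newcommand{\cjd}{\rangle}
\newcommand{\li}{\operatorname{li}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Prime geodesics in large dimension]
{An asymptotically optimal prime geodesic theorem for hyperbolic manifolds of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent On a compact quotient $\Gamma\backslash\hh^{n+1}$, the trace formula counts the closed geodesics of length at most $T$ with an error whose exponent is slightly larger than $n-\frac12$. We prove that for large $n$ the error is $O(e^{(n-1+2/\log n)T})$ on every such manifold, and that $n-1$ cannot be lowered. The result extends to convex co-compact quotients whose limit set has dimension close to $n$. It follows from a bound for exponential sums over the length spectrum at frequencies up to $e^{(1-\eps)T}$.
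\end{abstract}
\maketitle

\section{Introduction}

We determine the best exponent in the error term of the prime geodesic theorem for compact hyperbolic manifolds, up to a quantity which tends to zero as the dimension grows. The usual argument with the trace formula saves less than $e^{T/2}$ over the main term. We save $e^{(1-\eps)T}$, and arithmetic examples show that no more than $e^{T}$ can be saved in general. The proof also applies to convex co-compact manifolds with a large limit set.\\

Throughout, $\Gamma$ is a discrete, torsion-free, non-elementary group of orientation preserving isometries of $\hh^{n+1}$, acting co-compactly on the convex hull of its limit set. We call $X=\Gamma\backslash\hh^{n+1}$ convex co-compact and we write $\delta$ for the dimension of the limit set. Compact manifolds are included, with $\delta=n$. Let $\mc{P}$ be the set of oriented primitive closed geodesics, let $l(\gamma)$ be the length of $\gamma\in\mc P$, and let $N(T)$ be the number of $\gamma\in\mc P$ with $l(\gamma)\leq T$. When $\delta>\frac n2$, we list the eigenvalues of the Laplacian below $\frac{n^2}4$, with multiplicity, as $\alpha_i(n-\alpha_i)$ with $\frac n2<\alpha_i\leq\delta$. The error term is
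\[E(T):=N(T)-\sum_i\li(e^{\alpha_iT}),\qquad \li(x)=\int_2^x\frac{du}{\log u}.\]

From their formula for the $0$-trace of the wave operator, Guillarmou and Naud \cite{GN} deduced
\begin{equation}\label{classical}
E(T)=O\Big(\frac{e^{\beta_n(\delta)T}}{T}\Big),\qquad \beta_n(\delta)=\delta-\frac{\delta-n/2}{n+1}.
\end{equation}
For compact manifolds, Selberg's trace formula gives the same exponent
\[\beta_n(n)=n-\frac12+\frac1{2n+2}.\]
This is the $\frac34$ of Selberg and Huber for surfaces and the $\frac53$ of Sarnak \cite{Sa} for $3$-manifolds; see \cite{Gu} for higher dimensions. Better exponents have been published for arithmetic groups in dimension $2$ \cite{Iw,SY,AR} and in dimension $3$ \cite{BCCFL,LQ}, by methods which rely on Kloosterman sums and $L$-functions. Transfer operators \cite{Na,St} give some exponential saving for every $\delta$, but not an explicit one.\\

A saving of $e^{\eta T}$ requires control of the length spectrum at frequencies up to $e^{\eta T}$. We encode this spectrum in the measure
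\[\nu:=\sum_{\gamma\in\mc P}\sum_{j\geq1}l(\gamma)\,\boldsymbol\delta_{jl(\gamma)},\]
where $\boldsymbol\delta_u$ is the Dirac mass at $u$. Our first result is the following.

\begin{theo}\label{expsum}
Let $X=\Gamma\backslash\hh^{n+1}$ be convex co-compact, let $k\geq3$ be an integer with $n\geq40k^2$, and let $f\in C_0^\infty(-2,2)$. For $t\geq3$, $x=e^t$ and $1\leq|\tau|\leq x^{1-2/k}$, we have
\[\int f(u-t)e^{i\tau u}\,d\nu(u)=O\big(x^n|\tau|^{-c_kn}\big),\qquad c_k:=10^{-4}\,2^{-k}k^{-6}.\]
\end{theo}

\textsl{Remark}: on a compact manifold, the trace formula and Weyl's law bound the contribution of the large eigenvalues to this sum by $x^{n/2}|\tau|^n$. That bound is trivial once $|\tau|\geq x^{1/2}$, which is why the saving in (\ref{classical}) stays below $\frac12$.\\

We use the trace formula for low frequencies and Theorem \ref{expsum} for the others. This gives the counting result.

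\begin{theo}\label{pgt}
Let $X=\Gamma\backslash\hh^{n+1}$ be convex co-compact, possibly compact, and let $k\geq3$ be an integer such that
\begin{equation}\label{hyp}
n\geq10^5\,2^kk^6\,(n+1-\delta).
\end{equation}
Then for every $\theta>\delta-1+\frac2k$, as $T\to+\infty$,
\[N(T)=\sum_i\li(e^{\alpha_iT})+O(e^{\theta T}).\]
\end{theo}

There is an elementary obstruction at $\delta-1$. It comes from the integrality of traces, a mechanism which is familiar for arithmetic surfaces \cite{LS}.

\begin{prop}\label{sharp}
For every $n$ there is a compact manifold $\Gamma_0\backslash\hh^{n+1}$ such that, for $\Gamma_0$ and for each of its convex co-compact subgroups with $\delta>\frac n2$,
\[\limsup_{T\to+\infty}\ Te^{-(\delta-1)T}|E(T)|>0.\]
\end{prop}

For $\delta=n$ large, (\ref{hyp}) holds with $k=\lceil 1.1\log n\rceil$, so the two statements match in the limit.

\begin{cor}\label{opt}
Let $\theta_n$ be the infimum of the $\theta$ such that $E(T)=O(e^{\theta T})$ on every compact oriented hyperbolic manifold of dimension $n+1$. For all large $n$,
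\[n-1\leq\theta_n<n-1+\frac2{\log n}.\]
\end{cor}

\textsl{Remarks}. Under the assumptions of Theorem \ref{pgt}, we get
\[N(T+h)-N(T)\sim he^{\delta T}/T\quad\textrm{ as }h\to0\textrm{ with }h\geq e^{(\theta-\delta)T}.\]
In large dimension, lengths are therefore equidistributed down to the scale $e^{-(1-\eps)T}$, while the manifolds of Proposition \ref{sharp} have gaps of order $e^{-T}$. This is reminiscent of the theorem of Bentkus and G\"otze \cite{BG} on lattice points in ellipsoids of large dimension, where rational forms are the worst case. The constants in (\ref{hyp}) have not been optimized, and the theorem says nothing in low dimension. Whether $\theta_n=n-1$ for a fixed large $n$ is not settled here.\\

To prove Theorem \ref{expsum}, we cut a closed geodesic into $k$ short arcs and $k$ long arcs, and we freeze the long ones. At the precision $1/\tau$, the length is a sum of terms which each ignore one short arc, plus a single term which is multilinear in all of them. Repeated use of the Cauchy--Schwarz inequality removes the terms of the first kind. What remains is a bilinear sum whose matrix is a product of differences of holonomies. The unitary dual of $SO_0(n+1,1)$ forces this matrix to have rank at least $n/2$ with overwhelming probability. The resulting gain is proportional to $n$, and it pays for the Cauchy--Schwarz steps.

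Several of these ideas are borrowed. Second differences of lengths are the basis of Dolgopyat's method \cite{Do}. The alternation of free and frozen arcs comes from Bourgain--Dyatlov \cite{BD}, and was used with holonomies by Li--Naud--Pan \cite{LNP}. The elimination of functions which ignore one variable is that of Babai--Nisan--Szegedy \cite{BNS}. For the counting of holonomies by matrix coefficients, and for the role of the unitary dual in mixing rates, see \cite{MMO,EO}.

\section{Exponential sums over closed geodesics}

The constants in $O(\cdot)$, $\lesssim$ and $\asymp$ may depend on $\Gamma$ (hence on $n$), on $k$, and on fixed cutoff functions. They never depend on $x$, $\tau$, or the parameters $Y,Z$ below.

\subsection{Bruhat coordinates}
We equip $\rr^{n+2}$, with basis $e_0,e_1,\dots,e_n,e_\infty$, with the Lorentz form
\[\cjg\xi,\xi\cjd=2\xi_0\xi_\infty-\xi_1^2-\dots-\xi_n^2.\]
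Then $\hh^{n+1}$ is the sheet of $\{\cjg\xi,\xi\cjd=1\}$ through $o=(e_0+e_\infty)/\sqrt2$. Let $G$ be the identity component of the orthogonal group of this form. Let $K\simeq SO(n+1)$ be the stabilizer of $o$, and let $M=SO(n)$ be the subgroup fixing $e_0$ and $e_\infty$. For $r\in\rr$ and $u,v\in\rr^n$ we set
\[a_r=\begin{pmatrix}e^r&0&0\\0&I_n&0\\0&0&e^{-r}\end{pmatrix},\quad
N_-(u)=\begin{pmatrix}1&0&0\\u&I_n&0\\ |u|^2/2&u^{\top}&1\end{pmatrix},\quad N_+(v)=N_-(v)^{\top}.\]
For $m\in M$ we have
\begin{equation}\label{conj}
a_rmN_\pm(u)=N_\pm(e^{\pm r}mu)\,a_rm.
\end{equation}
Every $g\in G$ lies in $Ka_\ell K$ with $\ell=d(o,go)$, and its Euclidean operator norm is $\|g\|=e^{\ell}$. A volume comparison gives
\begin{equation}\label{count}
\#\{\gamma\in\Gamma:\|\gamma\|\leq R\}=O(R^n).
\end{equation}
The translation length $l(g)$ is the logarithm of the spectral radius of $g$.

The upper left entry $g_{00}=\cjg ge_0,e_\infty\cjd$ is non-negative. When it is positive, there is a unique factorization
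\[g=N_-(u(g))\,a_{r(g)}\,m(g)\,N_+(v(g)),\qquad e^{r(g)}=g_{00},\quad m(g)\in M.\]
We call $m(g)$ the holonomy of $g$. Fix a constant $C_0>1$. A \emph{block of size $Y\geq1$} is a set of the form
\[\mc B=\{g\in\kappa\Gamma\kappa':\ \|g\|\leq C_0Y,\ g_{00}\geq Y/C_0\},\qquad\kappa,\kappa'\in K.\]
It has $O(Y^n)$ elements, and on it $u(g)$, $v(g)$ and $r(g)-\log Y$ are bounded. We put
\[J(g):=Ye^{-r(g)}m(g),\]
which is a rotation multiplied by a scalar $\asymp1$. All estimates will be uniform in $\kappa$ and $\kappa'$.

If $g,g'\in\mc B$ and $|u(g)-u(g')|\leq2/Y$, then $g^{-1}g'$ is bounded, by (\ref{conj}). Likewise $g'g^{-1}$ is bounded if $|v(g)-v(g')|\leq2/Y$. Since $\Gamma$ is discrete, every ball $B\subset\rr^n$ of radius $1/Y$ satisfies
\begin{equation}\label{spacing}
\#\{g\in\mc B:u(g)\in B\}+\#\{g\in\mc B:v(g)\in B\}=O(1).
\end{equation}
This yields a version of the double large sieve of Bombieri and Iwaniec \cite{BI}.

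\begin{lem}\label{bilinear}
Let $\mc B,\mc B'$ be blocks of size $Y$. Let $\Xi$ be a real $n\times n$ matrix with $\|\Xi\|=O(1)$, and assume that $|\Xi\xi|\gtrsim Y^{-1/2}|\xi|$ on a subspace of dimension at least $n/2$. Then for all functions $a,b$ bounded by $1$,
\[\sum_{g\in\mc B}\sum_{g'\in\mc B'}a(g)b(g')e^{iYv(g)\cdot\Xi u(g')}=O(Y^{2n-n/8}).\]
\end{lem}
\textsl{Proof}: choose a Schwartz function $\omega$ on $\rr^n$, with compactly supported Fourier transform, such that $|\omega|\geq1$ on a fixed ball containing all the $v(g)$. Set
\[F(v)=\omega(v)\sum_{g'\in\mc B'}b(g')e^{iYv\cdot\Xi u(g')}.\]
The Fourier transform of $F$ is supported in a ball of radius $O(Y)$. By (\ref{spacing}) and the Plancherel--P\'olya inequality, $\sum_g|F(v(g))|^2\lesssim Y^n\|F\|_{L^2}^2$. By Cauchy--Schwarz, the square of the sum to be estimated is therefore $O(Y^{2n}\|F\|^2_{L^2})$. Expanding the square gives
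\[\|F\|_{L^2}^2\lesssim\#\{(g',g'')\in\mc B'\times\mc B':\ |\Xi(u(g')-u(g''))|\lesssim1/Y\}.\]
At least $n/2$ singular values of $\Xi$ are $\gtrsim Y^{-1/2}$. For a given $g'$, the point $u(g'')$ thus lies in a bounded box with at least $n/2$ sides of length $O(Y^{-1/2})$. By (\ref{spacing}) there are $O(Y^{n-n/4})$ such $g''$. Hence $\|F\|_{L^2}^2\lesssim Y^{2n-n/4}$.
\qed

\subsection{Non-concentration of holonomies}
An irreducible representation of $M$ or $K$ is labelled by its highest weight, which is a tuple of integers. We call the number of non-zero entries its \emph{depth}. We use three facts about $G$, valid for $n\geq3$.

\begin{enumerate}
\item[(a)] An irreducible unitary representation of $G$ is either tempered, or is the Langlands quotient of a principal series induced from some $\upsilon\in\hat M$ with a real parameter $\lambda$ such that
\[0<\lambda\leq\frac n2-\operatorname{depth}(\upsilon).\]
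Here the trivial representation has $\lambda=\frac n2$. See \cite{Hi,KS,BB}.
\item[(b)] The $K$-finite matrix coefficients of such a quotient are $O((1+r)e^{(\lambda-n/2)r})$ on $Ka_rK$, $r\geq0$. Those of a tempered irreducible representation satisfy the same bound with $\lambda=0$. See \cite[Ch.~VII and VIII]{Kn}.
\item[(c)] Let $q\geq1$ be an integer, and let $\pi$ be an irreducible unitary representation whose $K$-finite coefficients lie in $L^{2q+\eps}(G)$ for all $\eps>0$. Then for $K$-finite $w,w'$ and $r\geq0$,
\[|(\pi(a_r)w,w')|\leq C_n\big((1+r)e^{-nr/2}\big)^{1/q}\sqrt{d_wd_{w'}}\,\|w\|\,\|w'\|,\]
where $d_w$ is the dimension of the span of $\pi(K)w$. See \cite{CHH}.
\end{enumerate}

Let $\Delta_K$ be the non-negative Casimir operator of $K$, and write $\mc S(w)=\|(1+\Delta_K)^{n^2/2}w\|$.

\begin{lem}\label{decay}
Let $1\leq p<n/2$ be an integer and let $\pi$ be a unitary representation of $G$. If $w$ has no component along the $M$-types of depth at most $p$, then for all $w'$ and all $r\geq0$,
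\[|(\pi(a_r)w,w')|\lesssim e^{-pr/3}\mc S(w)\mc S(w').\]
The constant depends only on $n$.
\end{lem}
\textsl{Proof}: by a direct integral decomposition and Cauchy--Schwarz, we may assume that $\pi$ is irreducible and $w\neq0$. Suppose that $\pi$ is a Langlands quotient as in (a), with $\upsilon$ of depth $j$. Every $K$-type of $\pi$ contains $\upsilon$. By the interlacing rule for $SO(n)\subset SO(n+1)$, these $K$-types have depth at most $j+1$, and so do all the $M$-types that they contain. Since $w\neq0$, we get $j\geq p$, and hence $\lambda\leq\frac n2-p$.

The Haar measure has density $O(e^{nr})$ in the Cartan decomposition. So (b) shows that the $K$-finite coefficients of $\pi$ lie in $L^{n/p+\eps}(G)$, whether $\pi$ is tempered or not. We apply (c), with $q=\lceil n/2p\rceil\leq n/p$, to the $K$-isotypic components of $w$ and $w'$. The component $w_\mu$ of type $\mu$ satisfies $d_{w_\mu}\leq(\dim\mu)^2$. Since $n^2>\frac12\dim K$, Cauchy--Schwarz gives $\sum_\mu(\dim\mu)\|w_\mu\|\lesssim\mc S(w)$, and the lemma follows.
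\qed\\

From now on $k\geq3$ and $n\geq40k^2$. We set
\begin{equation}\label{param}
d=\Big\lfloor\frac n{2k}\Big\rfloor,\qquad p=\Big\lfloor\frac n{40k^2}\Big\rfloor,\qquad\sigma=Y^{-p/(12n^2)}.
\end{equation}
Since $n/2k\geq60$, we have $d(d-1)/2\geq0.116\,n^2/k^2$. Therefore
\begin{equation}\label{numer}
\frac{d(d-1)}2-3pn\geq\frac{n^2}{25k^2},\qquad p\geq\frac n{80k^2},\qquad\sigma^k\geq Y^{-1/2}.
\end{equation}
We say that a pair $(g,g')$ of elements of a block is \emph{degenerate} if
\[|(J(g)-J(g'))\xi|\leq\sigma|\xi|\]
for all $\xi$ in some subspace of dimension $d$.

\begin{prop}\label{holonomy}
Let $\mc B$ be a block of size $Y$ and let $g'\in\mc B$. The number of $g\in\mc B$ such that $(g,g')$ is degenerate is $O\big(Y^{n-n/(24000k^4)}\big)$.
\end{prop}
\textsl{Proof}: we may assume that $Y$ is large. Let $\mc V(\sigma)$ be the set of $m\in M$ such that $m-I$ has norm at most $\sigma$ on some $d$-plane. If $(g,g')$ is degenerate, the scalar factors of $J(g)$ and $J(g')$ differ by at most $\sigma$. Hence
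\begin{equation}\label{inV}
m(g)^{-1}\in\mc V(C\sigma)\,m(g')^{-1}.
\end{equation}
The Grassmannian of $d$-planes is covered by $O(\sigma^{-d(n-d)})$ balls of radius $\sigma$. The rotations which move a given orthonormal $d$-frame by $O(\sigma)$ have Haar measure $O(\sigma^{dn-d(d+1)/2})$. Thus $\mc V(\sigma)$ has measure $O(\sigma^{d(d-1)/2})$.

Let $C_1$ be a large constant. The $\sigma$-neighbourhood of $\mc V(C_1\sigma)$ is contained in $\mc V((C_1+1)\sigma)$. By mollification we obtain a smooth function $0\leq F\leq1$ on $M$ which equals $1$ on $\mc V(C_1\sigma)m(g')^{-1}$, whose support has measure $O(\sigma^{d(d-1)/2})$, and whose derivatives of order $j$ are $O(\sigma^{-j})$.

We first bound the count by a matrix coefficient. Let $\psi\geq0$ be a smooth function on $M$ of integral $1$, supported within $\sigma$ of the identity, whose derivatives of order $j$ are $O(\sigma^{-j-\dim M})$. Let $b\in C_0^\infty(\rr^{2n+1})$ be non-negative and equal to $1$ on a large ball. With $\kappa,\kappa'$ as in the definition of $\mc B$, define $\varphi_1,\varphi_2\in C_0^\infty(G)$ by
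\begin{align*}
\varphi_1\big(\kappa^{-1}N_-(u)N_+(v)a_rm\big)&=b(u,v,r)\psi(m),\\
\varphi_2\big(\kappa'N_+(v)N_-(u)a_rm\big)&=b(u,v,r)F(m),
\end{align*}
and by zero outside these open cells. Let $\Phi_i(y)=\sum_{\gamma\in\Gamma}\varphi_i(\gamma y)$, let $\pi$ be the right regular representation on $L^2(\Gamma\backslash G)$, and put $s=\log Y$. Then
\[(\pi(a_s)\Phi_2,\Phi_1)=\sum_{\gamma\in\Gamma}\int_G\varphi_1(y)\varphi_2(\gamma^{-1}ya_s)\,dy,\]
and all the terms are non-negative.

Suppose that $g=\kappa\gamma\kappa'\in\mc B$ satisfies (\ref{inV}). Take $y=\kappa^{-1}N_-(u)N_+(v)a_rm$ with $|u-u(g)|\leq1/Y$, $|v|\leq1$, $|r|\leq1$ and $\psi(m)\neq0$. By (\ref{conj}),
\[\gamma^{-1}ya_s=\kappa'\,N_+(-v(g))\,N_-(u')\,a_{r+s-r(g)}\,m(g)^{-1}m\,N_+(v'),\]
where
\[u'=e^{r(g)}m(g)^{-1}(u-u(g))=O(1),\qquad v'=e^{-r-s}m^{-1}v=O(1/Y).\]
The last factor $N_+(v')$ changes the coordinates of this point by $O(1/Y)=O(\sigma)$. So $\varphi_2(\gamma^{-1}ya_s)=1$, provided $C_1$ and the ball where $b=1$ are large enough. The integral of $\varphi_1$ over these $y$ is $\gtrsim Y^{-n}$. Hence the number we want to estimate is
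\begin{equation}\label{tocoeff}
O\big(Y^n(\pi(a_s)\Phi_2,\Phi_1)\big).
\end{equation}

Now write $F=F^\flat+F^\sharp$, where $F^\flat$ is the sum of the isotypic components $F_\upsilon$ of depth at most $p$. Split $\Phi_2=\Phi_2^\flat+\Phi_2^\sharp$ accordingly. The component $F_\upsilon$ is $\dim\upsilon$ times the convolution of $F$ with a character, so $|F_\upsilon|\leq(\dim\upsilon)^2\|F\|_{L^1}$. Applying this inequality to $(1+\sigma^2\Delta_M)^AF$, we get for every integer $A\geq0$
\[|F_\upsilon|\lesssim(\dim\upsilon)^2(1+\sigma^2|\upsilon|^2)^{-A}\sigma^{d(d-1)/2}.\]
A weight of depth at most $p$ is orthogonal to all but at most $pn$ positive roots. Weyl's dimension formula then gives $\dim\upsilon\lesssim(1+|\upsilon|)^{pn}$. Summing over these weights, which lie in $\zz^p$, and using (\ref{numer}), we obtain
\[\sup|F^\flat|\lesssim\sigma^{d(d-1)/2-2pn-p}\leq\sigma^{n^2/(25k^2)}=Y^{-p/(300k^2)}.\]
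The functions being periodized are supported in a fixed compact subset of $G$, so the sums over $\Gamma$ have $O(1)$ non-zero terms at each point. Since $\|\Phi_1\|_{L^1}=O(1)$, it follows that
\[(\pi(a_s)\Phi_2^\flat,\Phi_1)=O(Y^{-p/(300k^2)}).\]

Right translation by $M$ acts only on the factor $F$ of $\varphi_2$. Hence $\Phi_2^\sharp$ has no component of depth at most $p$. The $L^2$ Sobolev norms of $F^\sharp$ do not exceed those of $F$, so $\mc S(\Phi_2^\sharp)\lesssim\sigma^{-n^2}$. We also have $\mc S(\Phi_1)\lesssim\sigma^{-2n^2}$. By Lemma \ref{decay},
\[(\pi(a_s)\Phi_2^\sharp,\Phi_1)=O(Y^{-p/3}\sigma^{-3n^2})=O(Y^{-p/12}).\]
We insert the last two bounds in (\ref{tocoeff}) and use $p\geq n/(80k^2)$.
\qed

\subsection{The length of a product}
Let $\mc U$ be the open set of $k$-tuples $b=(b_1,\dots,b_k)$ of real $(n+2)\times(n+2)$ matrices such that $\|b_j\|<2C_0$ and $(b_j)_{00}>1/(2C_0)$ for all $j$.

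\begin{lem}\label{length}
Let $Z$ be large, and let $\zeta_j=e^{-\ell_j}$ satisfy $\zeta_j\lesssim Z^{-1}$ for $j<k$ and $\zeta_k\lesssim Z^{-2}$. There are real functions $L_1,\dots,L_k,R$ on $\mc U$, depending on $\zeta$ and $Y$, with the following properties. The function $L_j$ does not depend on $b_j$. The function $R$ is smooth, and $R$ and each of its derivatives are $O(Z^{-k})$. Finally, if $g_1,\dots,g_k\in G$ and $b=(g_1/Y,\dots,g_k/Y)\in\mc U$, then
\begin{multline*}
l(g_1a_{\ell_1}\cdots g_ka_{\ell_k})=\sum_{j=1}^kL_j(b)+R(b)\\
+\zeta_1\cdots\zeta_{k-1}\,Y^{2-k}\;v(g_1)\cdot J(g_2)\cdots J(g_{k-1})u(g_k).
\end{multline*}
\end{lem}
\textsl{Proof}: let $D(z)=\operatorname{diag}(1,zI_n,z^2)$, so that $a_{\ell_j}=e^{\ell_j}D(\zeta_j)$. For $b\in\mc U$ and $\zeta\in\rr^k$, consider
\[A(b,\zeta)=b_1D(\zeta_1)\cdots b_kD(\zeta_k).\]
The matrix $A(b,0)$ has rank one, and its non-zero eigenvalue $\prod_j(b_j)_{00}$ is bounded below. So for $\zeta$ in a fixed cube about $0$, the matrix $A(b,\zeta)$ has a simple dominant eigenvalue $e^{L(b,\zeta)}$. The function $L$ is real and smooth, and all its derivatives are bounded. The length in the statement equals $k\log Y+\sum_j\ell_j+L(b,\zeta)$, and we include the constant $k\log Y+\sum_j\ell_j$ in $L_1$.

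Let $P_j$ be the operator which sets $\zeta_j=0$. We expand
\[L=\sum_{S\subset\{1,\dots,k\}}L^S,\qquad L^S:=\prod_{j\in S}P_j\prod_{j\notin S}(1-P_j)L.\]
If $\zeta_i=\zeta_j=0$ with $i<j$, then $A$ has rank one and, reading the indices cyclically,
\[e^L=\tr A=\big(b_{i+1}D(\zeta_{i+1})\cdots b_j\big)_{00}\,\big(b_{j+1}D(\zeta_{j+1})\cdots b_i\big)_{00}.\]
Both factors are positive. The first does not involve $b_i$ and the second does not involve $b_j$. So every $L^S$ with $|S|\geq2$ is a sum of functions which each ignore one of the matrices. We collect these functions into $L_1,\dots,L_k$.

For any $S$, the function $L^S$ is $\prod_{j\notin S}\zeta_j$ times an average of the corresponding mixed derivative of $L$. If $S=\emptyset$, or if $S=\{i\}$ with $i<k$, this product is $O(Z^{-k})$. In the remaining case,
\[L^{\{k\}}=\zeta_1\cdots\zeta_{k-1}\,\partial_{\zeta_1}\cdots\partial_{\zeta_{k-1}}L(b,0)+O(Z^{-k}).\]
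These bounds persist under differentiation in $b$. We let $R$ be the sum of the $O(Z^{-k})$ terms.

It remains to compute the mixed derivative when $b_j=g_j/Y$. For $w\in\rr^n$, the Bruhat factorization of $g$ gives
\[gD(z)\begin{pmatrix}1\\ w\\ {*}\end{pmatrix}
=e^{r(g)}\big(1+z\,v(g)\cdot w\big)\begin{pmatrix}1\\ u(g)+ze^{-r(g)}m(g)w\\ {*}\end{pmatrix}+O(z^2).\]
Write $g_jD(\zeta_j)\cdots D(\zeta_{k-1})g_ke_0=c_j\,(1,w_j,*)^{\top}$. When $\zeta_k=0$ we have $L=\log c_1-k\log Y$. The formula above yields
\[\partial_{\zeta_1}\log c_1\big|_{\zeta_1=0}=v(g_1)\cdot w_2,\qquad
\partial_{\zeta_j}w_j\big|_{\zeta_j=0}=Y^{-1}J(g_j)w_{j+1}.\]
Since $w_k=u(g_k)$, successive differentiation gives the stated term.
\qed

\subsection{Cutting closed geodesics}
The next lemma turns the sum in Theorem \ref{expsum} into a sum over $\Gamma^{2k}$ with a fixed smooth weight.

\begin{lem}\label{cut}
There is a smooth compactly supported function $W$ of $2k$ real $(n+2)\times(n+2)$ matrices with the following property. For all $t_1,\dots,t_{2k}\geq0$ with sum $t\geq3$, and all $\tau\in\rr$,
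\[\int f(u-t)e^{i\tau u}d\nu(u)=\sum_{\gamma_1,\dots,\gamma_{2k}\in\Gamma}W(e^{-t_1}\gamma_1,\dots,e^{-t_{2k}}\gamma_{2k})\,e^{i\tau l(\gamma_1\cdots\gamma_{2k})}.\]
In every non-zero term, $\|\gamma_i\|\asymp e^{t_i}$ for all $i$ and $|l(\gamma_1\cdots\gamma_{2k})-t|\leq2$.
\end{lem}
\textsl{Proof}: choose $\chi\in C_0^\infty(\rr^{n+2})$ such that $\sum_{h\in\Gamma}\chi(h^{-1}z)=1$ on the convex hull of the limit set. For $\gamma\in\Gamma\setminus\{1\}$, let $c_\gamma(u)$ be the axis of $\gamma$, parametrized at unit speed in the direction of translation. The centralizer of $\gamma$ is generated by its primitive root. Unfolding each conjugacy class therefore gives
\[\int f(u-t)e^{i\tau u}d\nu(u)=\sum_{\gamma\neq1}f(l(\gamma)-t)e^{i\tau l(\gamma)}\int_\rr\chi(c_\gamma(u))\,du.\]
Put $s_i=t_1+\dots+t_i$ and $s_0=0$. For $1\leq i<2k$ we insert the factor $\sum_{h_i\in\Gamma}\chi(h_i^{-1}c_\gamma(u+s_i))=1$ in the integral. We set $h_0=1$, $h_{2k}=\gamma$ and $\gamma_i=h_{i-1}^{-1}h_i$. This gives a sum over $\Gamma^{2k}$, with $\gamma=\gamma_1\cdots\gamma_{2k}$ and with weight
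\begin{equation}\label{weight}
f(l(\gamma)-t)\int_\rr\prod_{i=0}^{2k-1}\chi\big(h_i^{-1}c_\gamma(u+s_i)\big)\,du.
\end{equation}
If the weight is not zero, then for some $u$ all the points $h_io$, $0\leq i\leq2k$, are within bounded distance of $c_\gamma(u+s_i)$. Hence $\|\gamma_i\|\asymp e^{t_i}$.

Let $B_i=e^{-t_i}\gamma_i$ and $A=B_1\cdots B_{2k}$, and let $*$ denote the Lorentz adjoint. The dominant eigenvalue of $A$ is $\Lambda=e^{l(\gamma)-t}$. We may take $c_\gamma(u)=e^uP+e^{-u}Q$, where
\[AP=\Lambda P,\quad A^*Q=\Lambda Q,\quad\cjg P,o\cjd=1,\quad2\cjg P,Q\cjd=1.\]
Then
\[h_i^{-1}c_\gamma(u+s_i)=e^u\Lambda^{-1}B_{i+1}\cdots B_{2k}P+e^{-u}(B_1\cdots B_i)^*Q.\]
Thus (\ref{weight}) is a function $W_0(B_1,\dots,B_{2k})$ in which the $t_i$ no longer appear. The same formulas define $W_0$ as a smooth function on the open set $\mc O$ of tuples for which $A$ has a simple, positive, strictly dominant eigenvalue whose eigenvector is not orthogonal to $o$. Indeed, the factor $i=0$ confines $u$ to a bounded interval, locally uniformly on $\mc O$.

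For a tuple of non-zero weight, the $B_i$ are bounded, $|\log\Lambda|\leq2$, the other eigenvalues of $A$ have modulus at most $e^{-3}$, and $P$ is a null vector. These conditions define a compact subset of $\mc O$. We obtain $W$ by multiplying $W_0$ by a function in $C_0^\infty(\mc O)$ which equals $1$ on that subset.
\qed

\subsection{Proof of Theorem \ref{expsum}}
By complex conjugation we may assume $\tau>0$. We may also assume that $\tau$ is large, since Lemma \ref{cut} and (\ref{count}) give the trivial bound $O(x^n)$. Set
\[Z=\tau^{1/k},\qquad Y=Z^{1/(k-1)}.\]
We apply Lemma \ref{cut} with $t_{2j-1}=\log Y$ for $1\leq j\leq k$, with $t_{2j}=\log Z$ for $j<k$, and with $t_{2k}$ equal to what is left of $t$. We have
\[Y^kZ^{k+1}=\tau^{1+\frac1k+\frac1{k-1}}\leq\tau^{\frac k{k-2}}\leq x,\]
so $t_{2k}\geq2\log Z$.

We freeze the long arcs $\gamma_2,\gamma_4,\dots,\gamma_{2k}$. By (\ref{count}), only $O(x^nY^{-kn})$ choices of them occur in non-zero terms. It is therefore enough to prove that, for each such choice, the sum $\Sigma$ over the short arcs satisfies
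\begin{equation}\label{goal}
Y^{-kn}\Sigma=O(\tau^{-c_kn}).
\end{equation}
Write $\gamma_{2j}=\kappa_ja_{\ell_j}\kappa_j'$ with $\kappa_j,\kappa_j'\in K$. The numbers $\zeta_j=e^{-\ell_j}$ satisfy $\zeta_j\asymp Z^{-1}$ for $j<k$ and $\zeta_k\lesssim Z^{-2}$. Put $g_j=\kappa'_{j-1}\gamma_{2j-1}\kappa_j$, where $\kappa_0'=\kappa_k'$, and $b_j=g_j/Y$. Then $\gamma_1\cdots\gamma_{2k}$ is conjugate to $g_1a_{\ell_1}\cdots g_ka_{\ell_k}$.

In a non-zero term, the $b_j$ are bounded and $b_1D(\zeta_1)\cdots b_kD(\zeta_k)$ has spectral radius $\asymp1$. This matrix is within $O(1/Z)$ of a matrix with spectral radius $\prod_j(b_j)_{00}$. The entries $(b_j)_{00}$ are non-negative and bounded, so each of them is $\gtrsim1$. Hence, for a suitable fixed $C_0$, we may take $\Sigma$ to be a sum over $\mc B_1\times\dots\times\mc B_k$, where $\mc B_j$ is the block of size $Y$ in $\kappa_{j-1}'\Gamma\kappa_j$.

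By Lemma \ref{length}, the phase is $\tau\sum_jL_j+\tau R+\phi$, where
\[\phi=\vartheta Y\,v(g_1)\cdot J(g_2)\cdots J(g_{k-1})u(g_k),\qquad
\vartheta=\tau\zeta_1\cdots\zeta_{k-1}Y^{1-k}\asymp1.\]
Since $\tau=Z^k$, the amplitude $We^{i\tau R}$ is a smooth function of $b\in\mc U$ with uniformly bounded derivatives. We multiply it by a fixed function in $C_0^\infty(\mc U)$ which equals $1$ when $\|b_j\|\leq C_0$ and $(b_j)_{00}\geq1/C_0$ for all $j$. By Fourier inversion, the result is a superposition, of bounded total mass, of products of characters of the separate matrices $b_j$. Each of these characters ignores at least one variable. So it suffices to bound
\[I=\mathbb E_{g_1,\dots,g_k}\ F_1\cdots F_k\,e^{i\phi},\]
where $|F_j|\leq1$ and $F_j$ does not depend on $g_j$. Here $\mathbb E_{g_j}$ stands for $Y^{-n}\sum_{g_j\in\mc B_j}$, which has total mass $O(1)$.

For $j=2,\dots,k-1$ in turn, we place the sum over $g_j$ innermost and apply Cauchy--Schwarz in all the other variables. This removes every copy of $F_j$ and replaces $g_j$ by a pair $(g_j,g_j')$. Because $\phi$ is linear in $J(g_j)$, this matrix is replaced in the phase by $J(g_j)-J(g_j')$. At the end only copies of $F_1$, $F_k$ and their conjugates remain, and each of them depends on at most one of $g_1$ and $g_k$. Thus
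\begin{equation}\label{box}
|I|^{2^{k-2}}\lesssim\mathbb E_{g_2,g_2',\dots,g_{k-1},g'_{k-1}}\ \sup_{|a|,|b|\leq1}\Big|\mathbb E_{g_1,g_k}\,a(g_1)b(g_k)e^{iYv(g_1)\cdot\Xi u(g_k)}\Big|,
\end{equation}
where
\[\Xi=\vartheta\,\big(J(g_2)-J(g_2')\big)\cdots\big(J(g_{k-1})-J(g'_{k-1})\big).\]

By Proposition \ref{holonomy}, the tuples in which some pair $(g_j,g_j')$ is degenerate contribute $O(Y^{-n/(24000k^4)})$ to (\ref{box}). For any other tuple, each factor $J(g_j)-J(g_j')$ has fewer than $d$ singular values in $[0,\sigma]$. It is therefore bounded below by $\sigma$ on a subspace of codimension less than $d$. We pull each of these subspaces back by the factors to its right and take the intersection. This gives a subspace of codimension at most $kd\leq n/2$ on which, by (\ref{numer}),
\[|\Xi\xi|\gtrsim\sigma^{k-2}|\xi|\geq Y^{-1/2}|\xi|.\]
By Lemma \ref{bilinear}, these tuples contribute $O(Y^{-n/8})$. Since $Y\geq\tau^{1/k^2}$, we conclude that
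\[|I|\lesssim Y^{-n/(6000\cdot2^kk^4)}\leq\tau^{-c_kn}.\]
This proves (\ref{goal}).
\qed

\section{The error term for prime geodesics}
We now deduce Theorem \ref{pgt} and then construct the examples of Proposition \ref{sharp}. Condition (\ref{hyp}) implies $n\geq40k^2$ and $\delta>\frac{3n}4+2$. We will use the a priori bound $\nu([0,t])=O(e^{\delta t})$, which follows from the leading term of the prime geodesic theorem (see \cite{Pe} for infinite volume).

Let $O_\gamma\in SO(n)$ be the rotational part of $\gamma\in\mc P$. Let $\tilde\nu$ be obtained from $\nu$ by dividing the mass attached to $(\gamma,j)$ by $\det(I-e^{-jl(\gamma)}O_\gamma^j)$, and let $l_0$ be the length of the shortest closed geodesic. The trace formula \cite[Theorem 1.1]{GN} implies that for $\varphi\in C_0^\infty(l_0/2,\infty)$,
\begin{equation}\label{trace}
\int\varphi\,d\tilde\nu=\sum_{s\in\mc R}m_s\int e^{su}\varphi(u)\,du+O\Big(\int e^{nu/2}|\varphi(u)|\,du\Big).
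\end{equation}
Here $\mc R$ is the set of resonances and $m_s$ is the multiplicity of $s$. The resonances with $\Re s>\frac n2$ are the $\alpha_i$, and $\sum_{|s|\leq r}m_s=O(r^{n+1})$ by Patterson--Perry \cite{PP}. For compact $X$, the same statements are Selberg's trace formula and Weyl's law, with $\mc R$ the set of $s$ such that $s(n-s)$ is an eigenvalue.

Let $\nu_0$ be the measure $\sum_ie^{\alpha_iu}du$ on $(0,\infty)$, and let $x=e^t$ be large. Let $F$ be a smooth function which vanishes on $[2,\infty)$ and is bounded together with its derivatives. We apply (\ref{trace}) to $F(u-t)$, multiplied by a fixed cutoff which vanishes near $(-\infty,l_0/2]$ and equals $1$ on $[l_0,\infty)$. After $n+2$ integrations by parts, a resonance with $\Re s\leq\frac n2$ contributes
\[O\big(x^{n/2}(1+|s|)^{-n-2}\|F\|_{C^{n+2}}\big),\]
and these contributions are summable. Moreover $d\tilde\nu=(1+O(e^{-u}))\,d\nu$. Hence
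\begin{equation}\label{low}
\int F(u-t)\,d(\nu-\nu_0)(u)=O\big(x^{n/2}\|F\|_{C^{n+2}}+x^{\delta-1}\|F\|_{\infty}\big).
\end{equation}

Fix a real $f\in C_0^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and put
\[\mc E(\tau)=\int f(u-t)e^{i\tau(u-t)}\,d(\nu-\nu_0)(u).\]
Trivially $\mc E(\tau)=O(x^\delta)$. We claim that
\begin{equation}\label{all}
\mc E(\tau)=O(x^{\delta-1})\qquad\textrm{for }|\tau|\leq x^{1-2/k}.
\end{equation}
For $|\tau|\leq x^{1/4}$ this follows from (\ref{low}), because $\frac n2+\frac{n+2}4<\delta-1$. For larger $|\tau|$, the part coming from $\nu_0$ is $O(x^\delta|\tau|^{-4})$, by integration by parts. The part coming from $\nu$ is $O(x^{n-c_kn/4})$, by Theorem \ref{expsum}. Condition (\ref{hyp}) gives $c_kn/4\geq n+1-\delta$, so (\ref{all}) follows.

We may assume that $\delta-1+\frac2k<\theta<\delta$. Let $H\asymp x^{\delta-\theta}$. Choose a smooth non-increasing function $\eta$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, and write
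\[\eta(Hu)=(1-f(u)^2)\eta(Hu)+f(u)g_H(u),\qquad g_H(u)=f(u)\eta(Hu).\]
The first summand does not depend on $H\geq1$. By (\ref{low}), its translate by $t$ has integral $O(x^{\delta-1})$ against $\nu-\nu_0$. For the second summand, the corresponding integral is $\frac1{2\pi}\int\hat g_H(\tau)\mc E(\tau)\,d\tau$, and for every $A$ we have
\[|\hat g_H(\tau)|\lesssim(1+|\tau|)^{-1}(1+|\tau|/H)^{-A}.\]
By (\ref{all}), the range $|\tau|\leq x^{1-2/k}$ contributes $O(x^{\delta-1}\log x)$. The remaining range contributes $O(1)$ when $A$ is large, since $\delta-\theta<1-\frac2k$. We obtain
\[\Psi_H(t):=\int\eta(H(u-t))\,d\nu(u)=\sum_i\frac{x^{\alpha_i}}{\alpha_i}+O\Big(\frac{x^\delta}H+x^{\delta-1}\log x\Big).\]
Since $\nu$ is positive, $\Psi_H(t-1/H)\leq\nu([0,t])\leq\Psi_H(t)$. Therefore
\[\nu([0,t])=\sum_i\frac{e^{\alpha_it}}{\alpha_i}+O(e^{\theta t}).\]
Finally,
\[\int_{(0,T]}\frac{d\nu(u)}u=\sum_{j\geq1}\frac1jN(T/j)=N(T)+O(e^{\delta T/2}),\]
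and $\delta/2<\theta$. An integration by parts on the left completes the proof of Theorem \ref{pgt}.
\qed\\

\textsl{Proof of Proposition \ref{sharp}}: consider the quadratic form
\[\sqrt2\,y_0^2-y_1^2-\dots-y_{n+1}^2,\]
whose Galois conjugate is definite. We identify the identity component of its orthogonal group with $G$. Fix an integer $q\geq4n+8$. Let $\Gamma_0$ be the group of elements of $G$ which have entries in $\zz[\sqrt2]$ and are congruent to the identity modulo $q$. It is a co-compact lattice \cite{BHC}, and it is torsion-free by Minkowski's lemma.

Let $\gamma\in\Gamma_0\setminus\{1\}$ and let $\gamma'$ be its Galois conjugate, which lies in a compact group. We have
\[\tr\gamma+\tr\gamma'\in2n+4+q\zz,\qquad|\tr\gamma'|\leq n+2,\qquad|\tr\gamma-e^{l(\gamma)}|\leq n+1.\]
Hence $e^{l(\gamma)}\in q\zz+[1,4n+7]$. For any subgroup of $\Gamma_0$, the function $N(\log x)$ is thus constant on each interval $[jq,jq+\frac12]$, $j\geq1$. On such an interval, $\sum_i\li(x^{\alpha_i})$ increases by at least a constant times $x^{\delta-1}/\log x$. So $|E(\log x)|\gtrsim x^{\delta-1}/\log x$ at one of the two endpoints.
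\qed

\end{document}
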